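\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Maximal rank of skew-symmetric tensors]{The maximal rank of skew-symmetric tensors of high order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ exceed an absolute constant and let $n$ be large in terms of $k$. We prove that every element of $\wedge^k\C^n$ is a sum of $\lceil\binom nk/(k(n-k)+1)\rceil$ decomposable tensors. Hence the maximal rank and the typical rank coincide, and both are given exactly by counting parameters. The proof constructs decomposable tensors which sum to zero and whose tangent spaces are independent, apart from the dependencies forced by $GL_n$ and boundedly many others.
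\end{abstract}

\maketitle

\section{Introduction}

Let $G(k,n)$ be the Grassmannian of $k$-dimensional subspaces of $\C^n$ in its Pl\"ucker embedding. The {\it rank} of $\omega\in\wedge^k\C^n$ is the least number of decomposable tensors with sum $\omega$. The tensors of rank at most $s$ are dense in the cone over the secant variety $\sigma_s(G(k,n))$. Waring's problem for skew-symmetric tensors asks for two numbers: the {\it typical rank} $\underline R(k,n)$, which is the rank of a general tensor, and the {\it maximal rank} $R(k,n)$. Put
\[
N=\binom nk,\qquad d=k(n-k)+1 .
\]
The decomposable tensors form a cone of dimension $d$, so
\[
\lceil N/d\rceil\le\underline R(k,n)\le R(k,n).
\]

A conjecture of Baur, Draisma and de Graaf \cite{BDG} on the dimensions of $\sigma_s(G(k,n))$ predicts that the first inequality is an equality for $3\le k\le n/2$, with finitely many exceptions. Abo, Ottaviani and Peterson \cite{AOP} proved that $\underline R(3,n)\sim n^2/18$; in their notation $G(k,n)$ is $Gr(k-1,n-1)$. Blomenhofer and Casarotti \cite{BC} later obtained $\underline R(k,n)\le N/d+d$ for all $k$.

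Less is known about the second inequality, because Terracini's lemma only describes general points. Blekherman and Teitler \cite{BT} showed that $R\le2\underline R$, and this was improved to $2\underline R-1$ in \cite{BHMT}. Skew-symmetric tensors in few variables are treated in \cite{ABMM}. For $n\times n\times n$ tensors, Buczy\'nski and Micha\l ek \cite{BM} recently showed that the maximal rank is $n^2/3+O(n^{3/2})$, so that the two ranks have the same leading term. Our main result determines both numbers exactly in high order.

\begin{theorem}\label{main}
There is an absolute constant $k_0$ such that, for all $k\ge k_0$ and $n\ge n_0(k)$,
\[
R(k,n)=\underline R(k,n)=\left\lceil\frac{\binom nk}{k(n-k)+1}\right\rceil .
\]
\end{theorem}

In this range, then, no tensor has larger rank than a general one. The constants are large and we have not tried to optimize them. In particular the theorem says nothing about $k=3$. It confirms the typical rank predicted in \cite{BDG}; we do not treat the dimensions of the smaller secant varieties.

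Theorem \ref{main} is deduced from a bound in terms of the symmetries of a tensor. Let $h(\omega)$ be the dimension of the stabilizer of $\omega$ in $GL_n$.

\begin{theorem}\label{stab}
If $k$ exceeds an absolute constant and $n$ is large in terms of $k$, then every $\omega\in\wedge^k\C^n$ satisfies
\[
\rk\omega\le\left\lceil\frac{N+h(\omega)+k^2}{d}\right\rceil .
\]
\end{theorem}

Following \cite{BM}, call a tuple of decomposable tensors with sum zero a {\it cancellation}. The criterion of \cite{BM} says that a cancellation of length $r$ whose tangent spaces span the ambient space bounds all ranks by $r$. However, a cancellation with finite stabilizer moves in an orbit of dimension $n^2$, so its tangent spaces can span only if $rd\ge N+n^2$. We therefore ask only that their span meet the orbit of $\omega$ transversally. For this the cancellation must be almost rigid modulo $GL_n$, and yet its points must behave like general points.

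We build it from two parts. The larger part (Section 3) consists of many points with independent tangent spaces, whose sum has a short expression. Here we use the monomial technique of \cite{E,CGG,AOP} and the stationarity argument of \cite{Ad,Ne,BC}. The smaller part (Sections 4 and 5) cancels this sum and removes its moduli by computing it with an arithmetic program. Encoding arithmetic in a configuration is an old idea of von Staudt and Mn\"ev \cite{Mn}. The point here is that the configuration acquires only boundedly many extra moduli, and that the relevant limit of its tangent spaces does not depend on the numbers computed. Theorem \ref{stab} is proved in Section 6. In Section 7 we deal with large stabilizers and deduce Theorem \ref{main}.

\section{Notation and definitions}

Throughout, $k$ exceeds a suitable absolute constant and $n$ is large in terms of $k$. Unless stated otherwise, implied constants and the positive constants $c$ may depend on $k$.

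Let $V=\C^n$, with basis $e_1,\dots,e_n$, and let $\Lambda=\wedge^kV$. The tangent space at $x=v_1\wedge\dots\wedge v_k\ne0$ is
\[
T_x=\sum_l v_1\wedge\dots\wedge v_{l-1}\wedge V\wedge v_{l+1}\wedge\dots\wedge v_k .
\]
It has dimension $d$. For a linear map $\xi$ we put $\xi\cdot x=\sum_lv_1\wedge\dots\wedge\xi(v_l)\wedge\dots\wedge v_k$.

We identify a monomial $e_I$ with the $k$-set $I$. The {\it distance} between $I$ and $I'$ is $k-|I\cap I'|$. The {\it ball} of $I$ is the set of monomials at distance at most $1$ from $I$. It is a basis of $T_{e_I}$, and monomials at distance at least $3$ have disjoint balls. We will use the following obvious bound:
\begin{equation}\label{cover}
\text{if each monomial of $\omega$ contains one of $s$ given $(k-1)$-sets, then }\rk\omega\le s.
\end{equation}

The first lemma is a variant of \cite[Lemma 2.1]{BM}.

\begin{lemma}\label{open}
Let $x_1,\dots,x_r$ be nonzero decomposable tensors with sum zero. Let $L=\sum T_{x_i}$ and $Z=GL(V)\omega$. If $L+T_zZ=\Lambda$ for some $z\in Z\cap L$, then $\rk\omega\le r$.
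\end{lemma}

\begin{proof}
Let $f:(V^k)^r\to\Lambda$ be the sum of wedge products, and let $y$ represent $(x_i)$. The map $(u,z',\eta)\mapsto\eta^{-1}f(y+\eta u)-z'$, with $z'\in Z$, is holomorphic and equals $df_y(u)-z'$ at $\eta=0$. By hypothesis the latter map has a zero at which it is a submersion. So there is a zero with $\eta\ne0$, and $\eta z'$ has rank at most $r$.
\end{proof}

The second is a form of the stationarity lemma \cite{Ad,Ne,BC}. Subspaces are {\it independent modulo $R$} if their images in the quotient by $R$ form a direct sum.

\begin{lemma}\label{station}
Consider an irreducible family of subspaces of dimension at most $\beta$, and let $j\ge1$. There are $i\in[j,j+\beta]$ and a subspace $R$ such that, for general members, $R\subset B_1+\dots+B_i$ and $B_0,\dots,B_i$ are independent modulo $R$. Every linear automorphism preserving the family preserves $R$.
\end{lemma}

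\begin{proof}
The dimension of $B_0\cap(B_1+\dots+B_i)$ is nondecreasing in $i$ and at most $\beta$. So it is the same for $i$ and $i+1$, for some $i\in[j,j+\beta]$. Then
\[
B_0\cap(B_1+\dots+B_i)=B_0\cap(B_1+\dots+B_{i+1})=B_0\cap(B_2+\dots+B_{i+1}).
\]
This space does not depend on $B_1$, and by symmetry it depends only on $B_0$. Let $R$ be the span of these spaces for general $B_0$. Then $R\subset B_1+\dots+B_i$ and $B_0\cap(B_1+\dots+B_i)\subset R$. By symmetry this gives the independence. The construction of $R$ is canonical.
\end{proof}

\section{Independent tangent spaces with a short sum}

Let $p\ge k$ be a power of $2$, let $3\le j\le k$, and choose distinct $c_1,\dots,c_j\in\F_p$. The code $\mathcal D=\{b\in\F_p^j:\sum b_l=\sum c_lb_l=0\}$ has $p^{j-2}$ words and minimum distance $3$. For any vectors $u_{l,b}$, orthogonality of characters gives
\begin{equation}\label{block}
p^2\sum_{b\in\mathcal D}u_{1,b_1}\wedge\dots\wedge u_{j,b_j}
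=\sum_{s,t\in\F_p}\ \bigwedge_{l=1}^j\Big(\sum_{b\in\F_p}(-1)^{\operatorname{tr}((s+tc_l)b)}u_{l,b}\Big).
\end{equation}

Take $j=\lfloor k/3\rfloor$ and $n/8k<p\le n/4k$. Let the $u_{l,b}$ be distinct basis vectors, and multiply \eqref{block} by $k-j$ further basis vectors. We obtain a tensor $\mathbf b$ which involves at most $n/2$ indices. It is a sum of $p^2$ decomposable tensors whose factors have coordinates $0,\pm1$. It is also a sum of $\rho=p^{j-2}$ multiples of monomials with disjoint balls. Let $B$ be the span of these balls, and put $\beta=\dim B=\rho d$.

\begin{lemma}\label{gap}
Let $R\subset\Lambda$ have dimension $\theta N$. If $\dim(gB\cap R)=\alpha\beta>0$ for general $g\in GL(V)$, then $\theta\ge\alpha+n^{-3}(1-\alpha)$.
\end{lemma}

\begin{proof}
We have $\dim(gB\cap R)\ge\alpha\beta$ for all $g$. This persists when $R$ is replaced by a Borel-fixed point of its orbit closure. So we may assume that $R$ is a set of monomials which is closed under lowering an index.

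Move the indices of $\mathbf b$ above $n/2$. Then $R$ contains a monomial with $k-1$ indices above $n/2$. Hence it contains every $k$-subset of $[1,n/2]$ through $1$, and $\theta\ge c/n$.

Let $\theta_1$ and $\theta_0$ be the densities of $R$ among the $k$-sets that do and do not contain $n$. Then $\theta=\theta_0-\frac kn(\theta_0-\theta_1)$ and $\theta_1\le\theta_0$. Join two independent random $k$-subsets of $[1,n-1]$ by exchanging their differing elements one at a time, in random order. There are at most $k$ steps, and each is a uniformly random pair $(J\cup i,J\cup i')$. Therefore
\begin{align*}
\theta_0(1-\theta_0)&\le k\Pr(J\cup i\in R,\ J\cup i'\notin R)\\
&\le k\Pr(J\cup i\in R,\ J\cup n\notin R)=k(\theta_0-\theta_1).
\end{align*}
It follows that $\theta(1-\theta)\le(k+1)(\theta_0-\theta_1)$.

Some index lies in a proportion at least $2(k-1)/n\ge(k+1)/n$ of the monomials of $B$. Averaging over the permutations that send this index to $n$ gives $\alpha\le\theta_0-\frac{k+1}n(\theta_0-\theta_1)$. Thus
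\[
\theta-\alpha\ge(\theta_0-\theta_1)/n\ge cn^{-2}(1-\theta),
\]
and the lemma follows because $1-\theta=(1-\alpha)-(\theta-\alpha)$.
\end{proof}

\begin{proposition}\label{bulk}
Let $F\subset\Lambda$ have dimension at most $N/n^3$. If $\dim F+(s+\beta)\beta<N$, then the sum of $F$ and $s$ general translates of $B$ is direct.
\end{proposition}

\begin{proof}
Apply Lemma \ref{station} in $\Lambda/F$. It gives $i\in[s,s+\beta]$ and a subspace $R\supset F$. Let $\dim(gB\cap R)=\alpha\beta$ for general $g$. If $\alpha=0$ we are done. The space $R/F$ is spanned by its intersections with the images of $i$ general translates, since it lies in their sum and they are independent modulo $R$. So if $\alpha>0$, then
\[
\dim R\le\dim F+i\alpha\beta<\alpha N+(1-\alpha)\dim F,
\]
contrary to Lemma \ref{gap}.
\end{proof}

\section{Rigid cancellations}

\begin{definition}
A {\it system of size $q$} consists of disjoint sets $U_1,\dots,U_k$ of {\it letters}, called {\it slots}, with $q\le|U_l|\le q+2$, an $\F_2$-vector space $\Gamma$ with $q^{41}\le|\Gamma|<2q^{41}$, and a {\it weight} $w(a)\in\Gamma$ for each letter $a$. The weight of a set of letters is the sum of their weights. We require:
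\begin{itemize}
\item[(W1)] no nonempty set of at most $40$ letters has weight zero;
\item[(W2)] for every nontrivial character $\chi$ of $\Gamma$, the average of $\chi\circ w$ over each slot has absolute value at most $q^{-1/3}$.
\end{itemize}
A {\it word} has one letter in each slot, and a {\it partial word} has at most one. A word of weight zero is {\it null}.
\end{definition}

By (W1), distinct null words differ in more than $20$ slots. Assign a vector $e_a$ to each letter, and to each word the corresponding wedge product. For $\chi\in\widehat\Gamma$ put $f_{l,\chi}=\sum_{a\in U_l}\chi(w(a))e_a$ and $x_\chi=f_{1,\chi}\wedge\dots\wedge f_{k,\chi}$. Then
\begin{equation}\label{poisson}
\frac1{|\Gamma|}\sum_\chi x_\chi=\sum_{\mathbf a\text{ null}}e_{\mathbf a}.
\end{equation}
When the $e_a$ are distinct basis vectors of $V$, up to sign, call a set of monomials {\it thin} if its members contain altogether at most $q^{0.9k}$ partial words of length $k-2$.

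\begin{lemma}[Rigidity]\label{rigid}
Let $q$ be large in terms of $k$, and let the $e_a$ be distinct basis vectors up to sign. Let $v_\chi\in T_{x_\chi}$. Suppose that every monomial of $\sum v_\chi$ lies in a thin set $\mathcal E$ or in the ball of a null word. Then there is a linear map $\xi$ with $v_\chi=\xi\cdot x_\chi$ for all $\chi$.
\end{lemma}

\begin{proof}
Take any $k-2$ slots, and discard up to two letters from each. By (W2), a random partial word on these slots has any given weight with probability $(1+o(1))/|\Gamma|$, as $q\to\infty$. So there are at least $cq^{k-43}$ partial words of each weight, and almost all of them lie in no member of $\mathcal E$.

Write $v_\chi=\sum_lf_{1,\chi}\wedge\dots\wedge u_{l,\chi}\wedge\dots\wedge f_{k,\chi}$. Put $\varphi_l(t)=\sum_\chi\chi(t)u_{l,\chi}\in V$, with coordinates $\varphi_l^a(t)$. Then $\sum v_\chi$ is the sum, over all $l$ and all partial words $\mathbf a$ omitting just the slot $l$, of $e_{\mathbf a}$ with $\varphi_l(w(\mathbf a))$ inserted in slot $l$.

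Adding multiples of $f_{l',\chi}$ to $u_{l,\chi}$ changes $\varphi_l^a(t)$, for $a\in U_{l'}$, by $\kappa_{ll'}(t+w(a))$. Here $\kappa_{ll'}$ can be any function on $\Gamma$, and the $v_\chi$ are unchanged provided $\sum_l\kappa_{ll}=0$. It suffices to make each $\varphi_l$ vanish outside $w(U_l)$ by such changes, for then $\xi(e_a)=\varphi_l(w(a))/|\Gamma|$ satisfies $u_{l,\chi}=\xi(f_{l,\chi})$. We treat three kinds of coordinates $a$.

(i) Suppose that $a$ is not a letter, and let $t\notin w(U_l)$. Some monomial outside $\mathcal E$ consists of $a$ and a partial word of weight $t$ omitting slot $l$. It is in no ball of a null word, and its coefficient is $\pm\varphi_l^a(t)$. So $\varphi_l^a(t)=0$.

(ii) Let $l'\ne l$, and let $a\ne a'$ in $U_{l'}$ be such that neither $t+w(a)$ nor $t+w(a')$ is in $w(U_l)$. Some monomial outside $\mathcal E$, of total weight $t$, consists of $a$, $a'$ and a partial word omitting the slots $l,l'$. It is in no ball of a null word. Its coefficient gives $\varphi_l^a(t+w(a))=\varphi_l^{a'}(t+w(a'))$. We remove this common value by the choice of $\kappa_{ll'}(t)$.

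(iii) It remains to treat $a\in U_l$. Fix $t\ne0$ and discard the letters $a\in U_l$ with $t+w(a)\in w(U_l)$. By (W1) there are at most two in each slot. A word of weight $t$ in the remaining letters is in no ball of a null word. If it is also outside $\mathcal E$, then $\sum_l\varphi_l^{a_l}(t+w(a_l))=0$. For a random such word, any two letters are jointly uniform up to a factor $1+o(1)$. On the remaining letters of $U_l$ write $\varphi_l^a(t+w(a))=\kappa_l+G_l(a)$, with $G_l$ of mean zero. Then
\[
0=\E\Big|\sum_l\kappa_l+\sum_lG_l(a_l)\Big|^2=(1+o(1))\Big(\Big|\sum_l\kappa_l\Big|^2+\sum_l\|G_l\|_2^2\Big).
\]
So all $G_l$ vanish and $\sum\kappa_l=0$. We take $\kappa_{ll}(t)=-\kappa_l$.
\end{proof}

We will use two systems. The {\it master} has letters $1,\dots,n$ and size $m=\lfloor n/k\rfloor$. Independent uniform weights satisfy (W1) and (W2) with probability tending to $1$, by the union bound and Hoeffding's inequality.

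The second system has a size $q$ depending only on $k$. Fix a linear code $\mathcal C\subset\F_2^k$ of dimension $\mu=\lceil3\log_2k\rceil$ with the following properties. Its $k$ coordinate functions are nonzero and distinct, and the supports of any two nonzero words, equal or not, share at least $k/8$ elements. A random generator matrix gives such a code. The {\it template} has letters $(l,a)$, where $l$ is the slot and $a\in\{*,0,1,\dots,q\}$. For $a\ge1$, the letters $(l,a)$ form {\it row} $a$. We mark the following words.
\begin{itemize}
\item The {\it special word} consists of the {\it special letters} $(l,*)$.
\item For $a\ge1$ and $u\in\mathcal C$, a {\it port} has the letter $(l,a)$ if $u_l=1$, and $(l,0)$ if $u_l=0$. For $u=0$ all rows give the same port $\mathbf o$.
\item Through each special letter there are four {\it links}. The other letters of a link are its {\it fillers}. We take the $4k(k-1)$ fillers in distinct rows.
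\end{itemize}
The special letters and the fillers form the {\it core}. Sets of letters are added as vectors over $\F_2$.

\begin{lemma}\label{template}
\begin{itemize}
\item[(i)] For large $q$ the template has weights satisfying (W1) and (W2), for which all marked words are null, and every null word with at most $40$ letters outside the core is special or a link.
\item[(ii)] A word in the span of the ports and of some links is a port or one of these links.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\K$ be the span of the marked words. An element of $\K$ is a sum of some links, possibly the special word, possibly $\mathbf o$, and {\it row components} $\{(l,0),(l,a):u_l=1\}$, with one $u\in\mathcal C$ for each row $a$.

(i) A nonzero row component contributes at least $k/8-1$ letters of its row outside the core. So an element of $\K$ with at most $40$ letters outside the core has no row component, and then it does not involve $\mathbf o$. If nonzero, it has at least $k-1$ letters. If it is a word, it is a single link or the special word, because a sum of several of these has more than $k$ letters.

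Choose the weights uniformly among those vanishing on $\K$. A set outside $\K$ has weight zero with probability $1/|\Gamma|$, and only $O(q^{40})$ sets have at most $40$ letters outside the core. This gives (W1) and the last assertion. Given the weights on $\mathbf o$, the rows without fillers are independent and their letters have uniform weights. So (W2) follows from Hoeffding's inequality.

(ii) Two nonzero row components put two letters in some slot. So does a link together with another link or with a nonzero row component, and so does the sum of a link and $\mathbf o$. The only words left are single links and ports.
\end{proof}

\section{Cancellations that compute}

Consider a polynomial map $\Psi:\C^\iota\to\Lambda$, written as a sum of wedge products of vectors. A {\it program} for $\Psi$ computes the coordinates of these vectors from the $\iota$ inputs and the constant $1$ by additions, subtractions and multiplications. Its {\it size} is the total number of inputs, operations and output coordinates.

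\begin{proposition}\label{program}
Suppose that $\Psi$ has a program of size at most $n^{0.7k}$. There are an integer $r_0\le N/n^{40}$ and a subspace $F\subset\Lambda$ with
\[
\dim F=r_0d-n^2-(k^2-k+1)-\iota
\]
which have the following property. For every $\tau\in\C^\iota$ and all small $\varepsilon\ne0$, the tensor $\Psi(\tau)$ is a sum of $r_0$ nonzero decomposable tensors, the span of whose tangent spaces contains all partial derivatives of $\Psi$ at $\tau$ and a subspace $F_\varepsilon$ with $\lim_{\varepsilon\to0}F_\varepsilon=F$.
\end{proposition}

It is essential that $F$ does not depend on $\tau$. The proof takes up this section.

\subsection*{Step 1: Equations}
Let $s(i)$ be the slot of $i$ in the master. We enlarge $V$ to a space $\widetilde V$ by adding basis vectors called {\it signals}. Each signal $p$ has a slot, and an {\it address} $a(p)$ in that slot of the master, to be chosen later. Put $z_p=p-e_{a(p)}$. An {\it assignment} $y$ gives each $z_p$ a value in $V$, and so defines a projection $\widetilde V\to V$. Let $\pi$ be the projection for $y=0$.

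An {\it equation} is a signed sum of terms, either all of the form $z_p\wedge e_j$ (a linear equation) or all of the form $z_p\wedge z_{p'}$ (a quadratic equation). All its terms must occupy the same two distinct slots. An assignment solves it if it sends it to zero. We can impose a relation $\sum\pm z_p=0$ among signals of one slot by multiplying it by $e_j$, for two indices $j$ of another slot.

Divide the pairs $(l,i)$, with $l\le k$ and $i\le n$, into $k^2-k+1$ classes. The {\it diagonal} class consists of the pairs with $l=s(i)$. The others are classified by $(l,s(i))$. A {\it register} of a given class has a signal in slot $l$ for each pair $(l,i)$ in the class. Writing $z_{l,i}$ for the corresponding vectors, we impose the equations
\[
z_{l,i}\wedge e_j+z_{l',j}\wedge e_i
\]
for all $(l,i),(l',j)$ in the class with $i\ne j$ and $l\ne s(j)$. They force $y(z_{l,i})\in\langle e_i,e_j\rangle$ for many $j$. Hence their solutions are $y(z_{l,i})=te_i$ for a single scalar $t$, the {\it value} of the register.

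Take a {\it unit} register in each class, and a diagonal register for each input. Additions, subtractions and copies define new registers by linear equations. For a product, let $z$ belong to a register of any class, $z'$ to a diagonal register, $z^u$ to a copy of the diagonal unit, and $z''$ to a new register in the class of $z$. Impose the quadratic equation
\[
z''_{l,i}\wedge z^u_{l',j}-z_{l,i}\wedge z'_{l',j}
\]
for one choice with $l\ne l'$ and $i\ne j$. In terms of values it reads $(t''u-tt')\,e_i\wedge e_j$. Multiplying a unit by a diagonal register transfers a value to any class. The $l$-th factor of each wedge product in $\Psi$ is then represented by a signal in slot $l$ with $z=\sum_iz_{l,i}$, where $z_{l,i}$ comes from a register holding its $i$-th coordinate. By inserting copies, we arrange that each register is used a bounded number of times.

Let $P$ be the number of quadratic equations, and $\mathcal S$ the solution space of the linear ones. The values of the units, inputs and products are coordinates on $\mathcal S$, so
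\begin{equation}\label{dimS}
\dim\mathcal S=(k^2-k+1)+\iota+P.
\end{equation}

A {\it tag} for an equation is a monomial of $\wedge^{k-2}V$ with one index in each of the slots the equation does not occupy. Each linear equation will get three disjoint tags. Each quadratic equation will get one tag $\mathbf t$, avoiding its $i$ and $j$. Let $m_1,\dots,m_P$ be the resulting monomials $\mathbf t\wedge e_i\wedge e_j$, and let $E$ be their span. Define
\[
\Phi=\sum(\text{tag})\wedge(\text{equation})+\sum z_{p_1}\wedge\dots\wedge z_{p_k}\ \in\wedge^k\widetilde V,
\]
where the second sum runs over the wedge products in $\Psi$. Expand $\Phi$ in the $e_i$ and the signals, without collecting terms. We get $O(n^{0.7k+2})$ signed monomials, each with one basis vector in every slot. Each tag and each address occurs in $O(n)$ of them.

\subsection*{Step 2: Gates}
To each of these terms attach a copy of the template, called a {\it gate}. Its special letters carry the basis vectors of the term. Every other letter will carry some $e_i$ from the same slot of the master. The {\it position} of a letter is the index of the image under $\pi$ of its vector. We require the positions in a gate to be distinct, and we pair up null words as follows.
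\begin{itemize}
\item Every port lies on a null word of the master, and is paired with it.
\item If a special letter carries a vector of $V$, two of its links lie on null words of the master and are paired with them. We call these links {\it attached}.
\item The gates carrying a given signal are arranged in a path. For consecutive gates, two links through this signal in the first are paired with two in the second. Paired links have the same positions.
\end{itemize}
Each link is used at most once.

The tag indices, the addresses, and the positions of the fillers of links between gates are the {\it shared variables}. A letter is {\it free} if it is neither special nor such a filler. The position of a special letter is a shared variable, with at most one exception in each gate: the {\it fixed} letter $e_j$ of a linear equation. A letter of a gate $g$ is {\it forced} for a gate $g'$ if it is fixed, or if its position is a shared variable which also occurs in $g'$. Forced letters lie in the core.

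\begin{lemma}\label{place}
The positions can be chosen so that the following hold.
\begin{itemize}
\item[(P1)] A null word of the master having at least $k-3$ positions in common with a gate is paired with a word of that gate.
\item[(P2)] If gates $g\ne g'$ have at least $k-5$ common positions, then at most $19$ of these belong to letters of $g$ not forced for $g'$.
\end{itemize}
\end{lemma}

\begin{proof}
First choose the shared variables independently, each uniformly from a subset of its slot of size at least $cm$. We can take these subsets so that the required distinctness is automatic. Indeed, a variable must avoid boundedly many given indices, four disjoint subsets suffice for the tags and addresses, and a filler shares a gate with boundedly many fillers. Then, independently for each gate, choose the free positions uniformly among the admissible choices. We will see that there are such choices.

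In this proof $w$ and $\Gamma$ refer to the master. Fix a gate, and let $\K_0$ be the span of its ports and attached links. We need $w$ to vanish on $\K_0$. Let $\Sigma$ be a set of letters, $f$ of them free, and suppose that the subspace $\K_\Sigma\subset\K_0$ supported on $\Sigma$ is nonzero. If its elements involve $a$ rows and $b$ links, then
\[
\dim\K_\Sigma\le\mu a+b+1,\qquad f\ge(k/8-1)a+(k-1)b-a.
\]
If $a=b=0$, then $\mathbf o\subset\Sigma$. As $\mu=O(\log k)$ with an absolute constant, we get in all cases
\begin{equation}\label{sparse}
f\ge k/10,\qquad|\Gamma|^{\dim\K_\Sigma}=O(m^{f/100}).
\end{equation}

Suppose that the letters in a set $Y$ have given positions, and the others are independent and uniform. For any space $\K_1$ of sets of letters, the probability that $w$ agrees on $\K_1$ with a given linear map is
\begin{equation}\label{fourier}
|\Gamma|^{-\dim\K_1}\sum_{\chi\in\K_1\otimes\widehat\Gamma}\theta_\chi,\qquad\theta_0=1,\quad|\theta_\chi|\le m^{-|\supp\chi\setminus Y|/3},
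\end{equation}
by Fourier inversion and (W2). Take $\K_1=\K_0$, and group the terms by their support, using \eqref{sparse}. If $Y$ consists of the non-free letters, the sum is $1+o(1)$. If $Y$ contains in addition $b$ free letters, the sum is $O(m^{b/100})$. So, conditionally on $w(\K_0)=0$, any $b$ free letters take given positions with probability $O(m^{-0.99b})$. In particular the positions are distinct with probability $1-o(1)$. Thus admissible choices exist, and the same bound holds for our distribution.

We next bound the probability that (P1) fails. It concerns a null word of the master consisting of the positions of a set $X$ of letters of the gate and at most three other indices. If $X+\K_0$ has an element with at most $37$ letters, then (W1) shows that $X\in\K_0$ and that there are no other indices. So (P1) holds for this word by Lemma \ref{template}(ii). Otherwise apply \eqref{fourier} to $\K_1=\K_0+\langle X\rangle$, with $Y$ consisting of the fixed letter, if any. The distribution of the gate has density $O(|\Gamma|^{\dim\K_0})$ with respect to the uniform one. Hence, for each $t\in\Gamma$,
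\[
\Pr(w(X)=t)=O\Big(|\Gamma|^{-1}+\max_{b\ge38}m^{b/100-(b-1)/3}\Big)=O(m^{-10}).
\]
There are $O(n^3)$ relevant values of $t$. So (P1) fails at a given gate with probability $O(n^{-7})$.

For (P2), condition on everything that determines $g'$. If $g$ and $g'$ have a common shared variable, the probability of failure is $O(n^{-19})$. If not, it is $O(n^{-0.99(k-6)})$.

Each of these bad events depends on boundedly many independent variables, namely shared variables and the random choices made in at most two gates. The events depending on a given variable have total probability
\[
O\big(n\cdot n^{-7}+n^2\cdot n^{-19}+n^{0.7k+3}\cdot n^{-0.99(k-6)}\big)=o(1).
\]
The Lov\'asz local lemma \cite{AS} says that all the events can be avoided if, for each of them, the events sharing a variable with it have total probability at most $1/8$. This proves the lemma.
\end{proof}

We record two consequences.
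\begin{itemize}
\item[(P3)] Two null words, of gates or of the master, whose positions are at distance at most $3$ are equal, paired, or both special.
\item[(P4)] Distinct tags share at most $k-5$ indices. Hence the spaces $\mathbf t\wedge\wedge^2V$, for all tags $\mathbf t$, are spanned by disjoint sets of monomials.
\end{itemize}
Within one system (P3) follows from (W1), and between a gate and the master it follows from (P1) and (W1). For two gates, (P2) and Lemma \ref{template}(i) show that each of the words is special or a link. By (P2) again, such a link is paired with a link of the other gate, and (W1) applies. Statement (P4) is immediate from (P2).

Now we give signs to the vectors carried by the letters. We want each port and each attached link to have sign $+$, links paired between gates to have opposite signs, and the special word to have the sign of its term in $\Phi$. The last condition is met by changing the sign of one special letter. To change the sign of a link, take one of its fillers $(l,a)$ and a word $u\in\mathcal C^\perp$ with $u_l=1$, and change the signs in row $a$ along $u$. No other marked word is affected.

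Add the identities \eqref{poisson} for all gates, and subtract the one for the master. Paired words cancel, and we obtain a decomposition
\[
\Phi=\tilde x_1+\dots+\tilde x_{r_0}.
\]
Its terms are multiples of the tensors $x_\chi$ of all the systems and of the null words that are neither paired nor special. All $\pi(\tilde x_i)$ are nonzero. The master has $O(m^{k-41})$ null words, so $r_0\le N/n^{40}$.

\subsection*{Step 3: The tangent spaces at $\pi$}
Suppose that $v_i\in T_{\pi(\tilde x_i)}$ and $\sum v_i\in E$. We claim that there is a linear map $\xi:\widetilde V\to V$ such that each $v_i$ is the derivative of $(\pi+t\xi)(\tilde x_i)$ at $t=0$.

The monomials having at least $k-2$ positions in some gate form a thin set for the master. This set contains $m_1,\dots,m_P$ and supports the contributions of all gates. By Lemma \ref{rigid}, the vectors $v_i$ at the points $x_\chi$ of the master are induced by a map $\xi_0:V\to V$. By \eqref{poisson}, the whole contribution of the master then lies in the balls of its null words.

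For a gate $g$, let $\mathcal E$ consist of these balls, the monomials $m_\nu$, and the monomials with at least $k-1$ positions in another gate. Each $m_\nu$ is within distance $2$ of a special word. So by (P1) and (P2), a partial word of $g$ of length $k-2$ contained in a member of $\mathcal E$ has all but $21$ letters in the core, or all but one in a port. Thus $\mathcal E$ is thin, once $q$ is large in terms of $k$. Lemma \ref{rigid} gives a map $\xi_g$, defined on the vectors carried by $g$, which induces the $v_i$ at the points $x_\chi$ of $g$.

Now $\sum v_i$ is a sum of one contribution for each null word, lying in its ball. By (P3), the ball of a non-special null word contains no $m_\nu$ and meets no other ball except that of its partner. So the maps of two systems induce the same tangent vector at paired words. At an unpaired non-special word, the vector $v_i$ is induced by the map of its own system.

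If $\eta\cdot(u_1\wedge\dots\wedge u_k)=0$ for independent $u_l$, then $\eta$ preserves their span and has trace zero on it. Apply this to $\eta=\xi_g-\xi_0$ and the ports of $g$. Any two coordinates of $\mathcal C$ are independent, so the ports through a letter have no other common letter. Hence $\eta$ multiplies the vector of $(l,0)$ by a scalar $\alpha_l$, and that of $(l,a)$ by a scalar $\alpha_l+\beta_{l,a}$. Moreover
\[
\sum_l\alpha_l=0,\qquad\sum_l\beta_{l,a}\big(1-(-1)^{u_l}\big)=0\quad(u\in\mathcal C).
\]
Distinct characters are linearly independent, so all $\beta_{l,a}$ vanish. Subtract $\alpha_l\pi$ from $\xi_g$ on slot $l$. This changes no tangent vector, and now $\xi_g=\xi_0$ on all non-special letters.

Consider a special letter at which two systems are joined by two pairs of links. The difference of their maps kills the fillers. By the trace condition, it sends the special letter into the span of the fillers of either link, and hence to zero. So all the maps glue to one map $\xi$, and the claim is proved.

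Since $\pi(z_p)=0$, the derivative $\sum v_i$ of $\Phi$ is the sum of the tagged linear equations evaluated at the assignment $z_p\mapsto\xi(z_p)$. It lies in $E$, so each summand vanishes by (P4). A $2$-vector killed by three disjoint tags is zero. Therefore this assignment lies in $\mathcal S$, and the tuples $(v_i)$ with sum in $E$ form a space of dimension at most $n^2+\dim\mathcal S$. Put $L_0=\sum T_{\pi(\tilde x_i)}$. As $\dim E=P$, equation \eqref{dimS} gives
\[
\dim(L_0+E)\ge r_0d-n^2-\dim\mathcal S+P=r_0d-n^2-(k^2-k+1)-\iota.
\]
The right side is positive, since $r_0\ge m^{41}+\iota$. Let $F\subset L_0+E$ have exactly this dimension.

\subsection*{Step 4: Conclusion}
For $y\in\mathcal S$, the assignment $\varepsilon y$ sends $\Phi$ to
\[
\varepsilon^2\sum_\nu Q_\nu(y)m_\nu+\varepsilon^k\widetilde\Psi(y),
\]
where the $Q_\nu$ are the quadrics $t''u-tt'$. Let $y(\tau)$ be the assignment obtained by running the program with units $1$ and inputs $\tau$. Then $Q_\nu(y(\tau))=0$ and $\widetilde\Psi(y(\tau))=\Psi(\tau)$. So the images of the $\varepsilon^{-k}\tilde x_i$ under $\varepsilon y(\tau)$ sum to $\Psi(\tau)$. Let $L_\varepsilon$ be the span of their tangent spaces. Differentiating in $\tau$ shows that $L_\varepsilon$ contains the partial derivatives of $\Psi$.

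As $\varepsilon\to0$ the individual tangent spaces tend to the $T_{\pi(\tilde x_i)}$. Differentiating in a direction $\dot y\in\mathcal S$ shows that $L_\varepsilon$ also contains
\[
\sum_\nu dQ_\nu(\dot y)m_\nu+\varepsilon^{k-2}d\widetilde\Psi(\dot y).
\]
The $dQ_\nu$ are independent, because they are unitriangular in the values of the product registers. So every vector of $L_0+E$ is a limit of vectors of $L_\varepsilon$. This proves Proposition \ref{program}. \qed

\section{The bound in terms of the stabilizer}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\omega\ne0$, $Z=GL(V)\omega$, $h=h(\omega)$ and $r=\lceil(N+h+k^2)/d\rceil$. With $\mathbf b,\rho,\beta$ as in Section 3, put
\[
J=\lceil2N/\beta\rceil,\qquad W=2\beta^2,\qquad K=2^{n^3}.
\]
Take matrices $g_1,\dots,g_J$ and decomposable tensors $x_1,\dots,x_\rho,S_1,\dots,S_{W-1}$. List the entries of the matrices and the coordinates of the factors of the tensors, and set them equal to $t,t^K,t^{K^2},\dots$. Let $S_W$ be a sum of $n^2$ decomposable tensors, defined in the same way from a second variable $t'$. Under this Kronecker substitution, a nonzero polynomial of degree less than $K$ stays nonzero.

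Write $(\sigma)_i=\sigma(\sigma-1)\cdots(\sigma-i+1)$, and consider
\[
\Psi=\sum_{i=1}^W\tau_iS_i-\sum_{i=1}^J(\sigma)_i\,g_i\mathbf b-\sum_{i=1}^\rho(\sigma')_i\,x_i .
\]
Its $W+4$ inputs are $t,t',\sigma,\sigma'$ and the $\tau_i$. Each power costs $n^3$ squarings. Using the expression of $\mathbf b$ with $p^2$ terms, we see that $\Psi$ has a program of size $O(n^{2k/3+8})$. Proposition \ref{program} gives $r_0$ and $F$, with
\[
\dim F=r_0d-n^2-W-\kappa,\qquad\kappa=k^2-k+5<k^2 .
\]

For $z\in Z$ and unitary $g$, the dimension of $F\cap gT_zZ$ is at most the trace of the product of the two orthogonal projections. By Schur's lemma this trace has average $\dim F\cdot\dim Z/N<1$. So we can choose $z\in Z$ with $F\cap T_zZ=0$.

Define integers $\sigma,\sigma'$ by $r-r_0=\sigma\rho+\sigma'$ and $0\le\sigma'<\rho$. Then $0\le\sigma\le J$. Put
\[
L'=F+\sum_{i\le\sigma}g_iB+\sum_{i\le\sigma'}T_{x_i}+\langle S_1,\dots,S_{W-1}\rangle .
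\]
We claim that $L'+T_zZ=\Lambda$ for general $t$. Suppose first that the $g_i,x_i,S_i$ are general. Since $W=2\beta^2$, Proposition \ref{bulk} applies to $F+T_zZ$ and $\sigma+1$ translates of $B$. The last translate contains $\sigma'$ independent tangent spaces. So the sum of $T_zZ$, $F$, the $g_iB$ and the $T_{x_i}$ is direct, of codimension
\[
N-(n^2-h)-(rd-n^2-W-\kappa)\le W-1 .
\]
Decomposable tensors span $\Lambda$, so $W-1$ general ones fill the quotient. Spanning is certified by a minor of degree at most $kN<K$ in the parameters. This proves the claim. Fix such a $t$, for which also the $g_i$ are invertible and the $x_i$ are nonzero.

Next we find $t'$ and $z'\in Z$ with
\begin{equation}\label{meet}
z'\in S_W+L',\qquad L'+T_{z'}Z=\Lambda .
\end{equation}
Let $a=\dim\Lambda/L'\le n^2$. We may assume $a>0$. The map $g\mapsto g\omega$ from $\operatorname{End}(V)$ to $\Lambda/L'$ is a submersion at some invertible $g$. Let $\psi$ be its restriction to an affine subspace $\C^a$ through $g$ on which it is \'etale at $g$. Let $\Delta$ be the product of the Jacobian of $\psi$ and the determinant on $\operatorname{End}(V)$.

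By Perron's theorem \cite{Pl}, any $a+1$ polynomials of degree at most $\delta$ in $a$ variables satisfy a nontrivial relation of degree at most $\delta^{a+1}$. So each coordinate of $\C^a$, and also $\Delta$, satisfies an equation over $\C[\psi]$ of total degree $2^{O(n^2\log n)}$. We may assume that the equation of $\Delta$ has nonzero constant coefficient. Let $H$ be the product of this coefficient and the leading coefficients of the other equations. Over $\{H\ne0\}$ the map $\psi$ is finite and dominant, hence surjective, and $\Delta$ does not vanish there. Sums of $n^2$ decomposable tensors cover $\Lambda/L'$, and $k\deg H<K$. Thus $H(S_W)\ne0$ for general $t'$, which gives \eqref{meet}.

Finally set all $\tau_i=0$. Then $-\Psi$ is a sum of $\sigma\rho+\sigma'$ nonzero decomposable tensors, whose tangent spaces span $\sum_{i\le\sigma}g_iB+\sum_{i\le\sigma'}T_{x_i}$. Together with the $r_0$ tensors from Proposition \ref{program}, they form a cancellation of length $r$. The span $L$ of its tangent spaces contains every $S_i=\partial\Psi/\partial\tau_i$, and it contains a subspace $L'_\varepsilon$ tending to $L'$. A transversal intersection survives a small perturbation, so for small $\varepsilon$ there is a point of $Z$ satisfying \eqref{meet} with $L'_\varepsilon$ in place of $L'$. This point lies in $L$, and Lemma \ref{open} gives $\rk\omega\le r$.
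\end{proof}

Since $h(\omega)\le n^2$, we obtain in particular
\begin{equation}\label{crude}
R(k,n)\le N/d+O(n).
\end{equation}

\section{Tensors with large stabilizer}

Enlarging $k$, we may assume that \eqref{crude} holds in all orders between $k/2$ and $k$. For $\lambda\in\mathbb R^n$ put $\lambda(I)=\sum_{i\in I}\lambda_i$. We call $\lambda$ {\it symmetric} if $-\lambda$ is a permutation of $\lambda$.

\begin{lemma}\label{half}
Let $0<\delta<1$, let $k$ be large in terms of $\delta$, and let $n$ be large in terms of $k$. Let $\lambda\in[-1,1]^n$ be symmetric. If every monomial $I$ of $\omega$ has $\lambda(I)\ge\delta\sqrt k$, then $\rk\omega\le(1-\delta/100)N/d$.
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $k\to\infty$, and $c$ is absolute. As $n$ is large, we may estimate the density of a family of $k$-sets by drawing the indices independently.

Order the $\lambda_i$ decreasingly, and cut $[1,n]$ into $b=\lfloor k^{1/10}\rfloor$ intervals of almost equal length. Let $\bar\lambda_i$ be the average of $\lambda$ on the interval of $i$. The difference $\lambda-\bar\lambda$ is bounded by $2$, has mean zero, and has mean square at most $5/b$. By Bernstein's inequality, its sum over $k$ or $k-1$ random indices exceeds $\delta\sqrt k/5$ in absolute value with probability at most $2e^{-c\delta^2b}$.

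Choose $\theta\in[\delta\sqrt k/2,3\delta\sqrt k/4]$ so that the layer $\theta\le\bar\lambda(I)<\theta+2$ has density at most $10/(\delta\sqrt k)$. Let $\mathcal I=\{I:\bar\lambda(I)\ge\theta\}$. In a monomial of $\omega$ outside $\mathcal I$, every $(k-1)$-subset has a large sum of $\lambda-\bar\lambda$. Since $\binom n{k-1}\le k^2N/d$, the bound \eqref{cover} shows that these monomials contribute rank $o(N/d)$.

Up to a term bounded by $1$, the variable $\lambda(I)$ is distributed as the difference of two independent sums of $\lfloor k/2\rfloor$ terms. Each sum lies in $[-\sqrt k,\sqrt k]$ with probability at least $1/2$. Cutting this range into $\lceil16/\delta\rceil$ equal parts and using the Cauchy--Schwarz inequality, we get $\Pr(|\lambda(I)|<\delta\sqrt k/4)\ge\delta/68$. By symmetry,
\begin{equation}\label{density}
|\mathcal I|\le\big(1/2-\delta/136+o(1)\big)N .
\end{equation}
It therefore suffices to show that all tensors in the span $\Lambda_{\mathcal I}$ of $\mathcal I$ have rank at most $(2|\mathcal I|+o(N))/d$.

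The {\it type} of a monomial is the multiset of the intervals of its indices. Its {\it lower ball} consists of the monomials obtained by replacing one index by an index in the same or an earlier interval. Let $\eta=k^{-1/4}$. Call $I\in\mathcal I$ {\it exceptional} if it lies in the layer above, or if
\[
\sum_{i\in I}\#\{\text{indices in the interval of $i$ or in a later one}\}<(1/2-\eta)kn .
\]
This depends only on the type. By Hoeffding's inequality the exceptional monomials have density $o(1/b)$. Give each $I\in\mathcal I$ the mass $(2+8\eta)/kn$, multiplied by $b$ if $I$ is exceptional. The total mass is $M=(2|\mathcal I|+o(N))/d$. Every $I'\in\mathcal I$ lies in lower balls of total mass at least $1$. If $I'$ is exceptional, its neighbours of the same type suffice. If not, all its neighbours lie in $\mathcal I$, and the count follows from the definition.

Fix a power of two $p\in[k,2k)$, and use \eqref{block} with $j=k$. A {\it block} of type $(z_1,\dots,z_k)$ is the resulting cancellation, with arbitrary vectors $u_{l,\cdot}$ in the span $V_{z_l}$ of the first $z_l$ intervals. We allow the $l$-th factor of each of its $p^{k-2}+p^2$ terms to vary in $V_{z_l}$. For types occurring in $\mathcal I$, the terms and the resulting tangent vectors lie in $\Lambda_{\mathcal I}$.

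Let $J=\lceil\eta'N/d\rceil$, with $\eta'>0$ small in terms of $k$. A {\it bundle} has $\lceil M_z/(Jp^{k-2})\rceil$ blocks of each type $z$, where $M_z$ is the total mass of that type. Its size is bounded in terms of $k$, and $J$ bundles have $M+o(N/d)$ terms. Specialize the vectors $u_{l,\cdot}$ of a bundle to distinct random basis vectors in the intervals $z_l$. Its tangent span then contains disjoint lower balls, whose centres are uniform in their types. So it contains any given monomial of $\mathcal I$ with probability at least $1/J$. Consequently, for each monomial subspace $R\subset\Lambda_{\mathcal I}$, the tangent span of a general bundle has dimension at least $(\codim R)/J$ modulo $R$.

Apply Lemma \ref{station} to these spans, with $j=J$. The space $R$ is invariant under the diagonal torus, so it is monomial. Since $J+1$ of the spans are independent modulo $R$, we must have $R=\Lambda_{\mathcal I}$. Thus $J+O_k(n)$ general bundles form a cancellation at which the sum map to $\Lambda_{\mathcal I}$ is a submersion. As in \cite{BM}, the image is a cone containing a neighbourhood of zero, so it is all of $\Lambda_{\mathcal I}$. With \eqref{density}, this proves the lemma.
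\end{proof}

\begin{proposition}\label{nilp}
If $A\cdot\omega=0$ for a nonzero nilpotent $A$, then $\rk\omega\le N/d$.
\end{proposition}

\begin{proof}
Complete $A$ to an $\mathfrak{sl}_2$-triple, and diagonalize its semisimple element. The eigenvalues form a nonzero symmetric vector $\lambda$. Since $\omega$ is a sum of highest weight vectors, all its monomials have $\lambda(I)\ge0$. Match the indices of nonzero weight in pairs of opposite weights.

Put $\epsilon=10^{-10}$. Let $D$ be the union of the $\lfloor\epsilon n/2\rfloor$ pairs of largest absolute weight, or of all pairs if there are fewer. Write $|D|=\nu n$, so that $2/n\le\nu\le\epsilon$. Expand
\[
\omega=\sum_{J\subset D}e_J\wedge\omega_J,
\]
where $\omega_J$ involves no index of $D$. Its monomials have weight at least $-\lambda(J)$. By \eqref{cover}, the terms with $|J|>k/2$ have total rank at most $2^k\nu^{k/2}\binom n{k-1}\le\nu N/d$.

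For $j=|J|\le k/2$, let $N_j$ and $d_j$ be the values of $N$ and $d$ for $\wedge^{k-j}\C^{n-\nu n}$. Then $d/d_j\le(1+2j/k)(1+2\nu)$. Suppose that
\[
\rk\omega_J\le\gamma(J)N_j/d_j+O(n),\qquad0\le\gamma(J)\le1 .
\]
By \eqref{crude} we may always take $\gamma(J)=1$; for $j>k/2$ the value of $\gamma(J)\in[0,1]$ is immaterial. Let $J=I\cap D$ for a uniform $k$-set $I$, so that $\E j=k\nu$. The error terms add up to $O(n^{k/2+1})\le\nu N/d$. Hence
\begin{equation}\label{cost}
\rk\omega\le\big(\E\gamma(J)+7\nu\big)N/d .
\end{equation}

Suppose first that $\lambda$ vanishes outside $D$. Then we may take $\gamma(J)=0$ when $\lambda(J)<0$. With probability at least
\[
1-(1-\nu)^k-k^2\nu/n\ge\tfrac12\min(k\nu,1),
\]
the set $J$ contains exactly one element of some pair. Exchanging it with its partner, for the first such pair, changes $\lambda(J)$. Together with the symmetry of $\lambda$, this gives $\Pr(\lambda(J)<0)\ge\frac18\min(k\nu,1)\ge7\nu$. Now \eqref{cost} applies.

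Otherwise, scale $\lambda$ so that $|\lambda_i|\ge1$ on $D$ and $|\lambda_i|\le1$ elsewhere. With probability close to $1$, the set $J$ contains no pair and $\epsilon k/2\le j\le k/2$. Given the pairs that it meets, $\lambda(J)$ is then a sum with independent signs, of variance at least $j$. Its fourth moment is at most three times the square of its variance. By the Paley--Zygmund inequality and symmetry, it is at most $-\sqrt{\epsilon k}/2$ with conditional probability at least $1/24$. For these $J$, Lemma \ref{half} applies to $\omega_J$ with $\delta=\sqrt\epsilon/2$. So
\[
\E\gamma(J)\le1-\frac1{25}\cdot\frac{\sqrt\epsilon}{200}\le1-7\epsilon,
\]
and \eqref{cost} applies again.
\end{proof}

\begin{proposition}\label{torus}
If $\rk\omega>N/d$, then $h(\omega)\le2n^{1-1/k}$.
\end{proposition}

\begin{proof}
By Proposition \ref{nilp}, the Lie algebra $\mathfrak h$ of the stabilizer has no nonzero nilpotent element. So the identity component of the stabilizer is a torus, which we take to be diagonal.

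For each $i$ write $\omega=\omega'+e_i\wedge\omega_i$, where $\omega'$ and $\omega_i$ do not involve $e_i$. By \eqref{crude} in $n-1$ variables, $\rk\omega'\le N/d-cn^{k-2}$. So $\rk\omega_i\ge cn^{k-2}$. Take a maximal family of disjoint monomials of $\omega_i$, and let $s$ be its size. Every monomial of $\omega_i$ meets their union, so $\rk\omega_i\le ksn^{k-3}$ by \eqref{cover}. Thus $s\ge cn$.

Put each index in a set $\Sigma$ independently with probability $n^{-1/k}$. The probability that $\Sigma$ contains no monomial of $\omega_i$ is at most $\exp(-cn^{1/k})$. So some $\Sigma$ with at most $2n^{1-1/k}$ elements contains a monomial of every $\omega_i$. The diagonal entries of an element of $\mathfrak h$ sum to zero on each monomial of $\omega$. Hence they are determined by the entries in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=\lceil N/d\rceil$ and $e=rd-N\ge0$. We have
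\[
k!\,k^kN=\prod_{i=1}^k(d+ik-1)\equiv\prod_{i=1}^k(ik-1)\pmod d .
\]
So $k!\,k^ke+\prod_i(ik-1)$ is a positive multiple of $d$. It follows that $e\ge cn$ for large $n$.

Suppose that $\rk\omega>r$. By Proposition \ref{torus} we have $h(\omega)+k^2\le e$, and then Theorem \ref{stab} gives $\rk\omega\le r$, a contradiction. Therefore $R(k,n)\le r\le\underline R(k,n)$, and the three numbers are equal.
\end{proof}

\end{document}
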